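\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newcounter{ndefinition}
\newcommand{\defi}{\medskip\refstepcounter{ndefinition}\noindent\textbf{Definition \thendefinition\ }}
\newcounter{nrem}
\newcommand{\rem}{\medskip\refstepcounter{nrem}\noindent\textbf{Remark \thenrem\ }}
\newcommand{\dem}{\noindent\textbf{Proof }}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newtheorem{lemme}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{theo}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\kb}{\overline{k}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\rd}{\operatorname{rd}}

\begin{document}

\title{Lehmer's problem and the number of small points on abelian varieties}
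\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By Northcott's theorem, an abelian variety over a number field has only finitely many algebraic points of bounded degree and bounded N\'eron--Tate height, and its points of height zero are the torsion points. The height and the description of its zeros both extend to subvarieties (see \cite{zhang}, \cite{daviphi}). Lehmer's problem asks how close to zero the other heights can come, in terms of the degree. For a simple variety, the expected answer is the following (\cite{daviphi}, see also \cite{ratazzi2}).

\begin{conj}\label{conj1} \textnormal{(David--Philippon)} Let $A$ be a geometrically simple abelian variety of dimension $g$ over a number field $k$, with an ample symmetric line bundle $\LL$. There is $c(A,\LL)>0$ such that every $k$-irreducible subvariety $V\neq A$ which does not consist of torsion points satisfies
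\[\frac{\hh(V)}{\deg V}\geq c(A,\LL)\,(\deg V)^{-\frac{1}{g-\dim V}}.\]
\end{conj}

\noindent When $V$ is the Galois orbit of a point $P$ of degree $D$, this is the conjecture $\hh(P)\gg D^{-1/g}$ of David and Hindry \cite{davidhindry}. The proofs that come near it need an endomorphism lifting a Frobenius morphism, and no such endomorphism is available on a general abelian variety. We show here that the exponent $1/g$ nevertheless governs the distribution of small points on every abelian variety, with no hypothesis on its endomorphisms or its reductions.

\subsection{Degree and height}

Let $k\subset\kb\subset\CC$ be a number field and its algebraic closure. Let $A/k$ be an abelian variety of dimension $g\geq1$, with an ample symmetric line bundle $\LL$. Subvarieties are closed and reduced, and their degrees are taken with respect to $\LL$. The letter $c$ denotes a positive constant depending only on $(A,\LL,k)$, which may change from line to line. Numbered constants keep their value.

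For a place $v$ of $k$, we let $|\cdot|_v$ extend the usual absolute value of $\QQ_v$, we write $\CC_v$ for the completed algebraic closure of $k_v$, and we put $n_v=[k_v:\QQ_v]/[k:\QQ]$. The place given by $k\subset\CC$ is called $v_0$.

\defi The \textit{degree} of $P\in A(\kb)$ is $[k(P):k]$. The \textit{root discriminant} of a number field $K$ is $\rd K=|\operatorname{disc}K|^{1/[K:\QQ]}$.

\defi Rigidify $\LL$ at the origin. The \textit{canonical metrics} $\|\cdot\|_v$ are those for which the isomorphisms $[m]^*\LL\simeq\LL^{m^2}$ are isometries \cite{zhang}. If $P$ has degree $D$ and $s\in H^0(A,\LL^n)$ does not vanish at $P$, the \textit{N\'eron--Tate height} of $P$ is given by
\begin{equation}\label{hauteur}
n\,\hh(P)=-\sum_v\frac{n_v}{D}\sum_{\sigma}\log\|s(\sigma P)\|_v,
\end{equation}
where $\sigma$ runs over the $k$-embeddings of $k(P)$ in $\CC_v$. We write $\|s\|_v$ for the supremum of $\|s(x)\|_v$ on $A(\CC_v)$.

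\defi For an integer $D\geq1$ and a real number $t>0$, we put
\[\NN(D,t)=\operatorname{card}\left\{P\in A(\kb)\ :\ [k(P):k]\leq D,\ \hh(P)\leq t\right\}.\]
The field $k(P)$ is not fixed in this count.

\subsection{Results}

For C.M. varieties, Conjecture \ref{conj1} is known up to a power of the logarithm of the degree. This is due to Laurent \cite{laurent} for elliptic curves, to David and Hindry \cite{davidhindry} for points, and to Ratazzi \cite{ratazzi1} for subvarieties, with a sharper bound for hypersurfaces in \cite{ratazzi2}. Mello \cite{mello} recently obtained $D^{-1-o(1)}$ for elliptic curves with a supersingular prime. In positive dimension, Galateau \cite{galateau} replaced complex multiplication by a hypothesis on ordinary primes.

For points of an arbitrary abelian variety, the reference result is Masser's counting theorem (\cite{masser}; see \cite{gr} for the sharp and explicit form). It says that a \textit{given} field of degree $D$ carries at most $c(D\log 3D)^g$ points of height at most $1/(cD)$, and it implies $\hh(P)\gg D^{-2g-1}(\log 3D)^{-2g}$ for $P$ of infinite order. When the field varies, Schmidt's estimate \cite{schmidt} gives $\log\NN(D,t)\leq cD^2$ for $t\leq1$, a bound that does not improve as $t$ tends to $0$. Counts that are sensitive to small heights were obtained for $\mathbb{G}_m$ by Dubickas and Konyagin \cite{dk}.

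Our main result is uniform in $D$ and $t$.

\begin{theo}\label{theo1} Let $A/k$ be any abelian variety, and let $\gamma$ be the least dimension of a non-zero abelian subvariety of $A_{\kb}$. There are $c=c(A,\LL,k)$ and $\kappa=\kappa(g)$ such that, for all $D\geq1$ and $0<t\leq1$,
\begin{equation}\label{majoration}
\log\NN(D,t)\leq c\log 3D+c\left(D^{1+\frac1\gamma}\,t+D^2t^{\gamma}\right)(\log 3D)^{\kappa}.
\end{equation}
Moreover, if $Dt^\gamma\geq c\log 3D$, then
\begin{equation}\label{encadrement}
c^{-1}D^2t^{\gamma}\leq\log\NN(D,t)\leq c\,D^2t^{\gamma}(\log 3D)^{\kappa}.
\end{equation}
\end{theo}

\noindent Thus $\log\NN(D,t)$ is determined, up to a power of $\log D$, all the way down to the threshold predicted by David and Hindry. Four choices of $t$ give the following.

\begin{coro}\label{coro1} Suppose that $A$ is geometrically simple and that $D$ is large. Among the points of degree at most $D$,
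\begin{enumerate}
\item all but at most $D^c$ satisfy $\hh(P)\geq D^{-1-1/g}(\log D)^{-\kappa}$;
\item all but at most $\exp\left(cD^{1/g}(\log D)^\kappa\right)$ satisfy Lehmer's inequality $\hh(P)\geq 1/D$;
\item all but at most $\exp(cD/\log D)$ satisfy $\hh(P)\geq D^{-1/g}(\log D)^{-\kappa-1}$;
\item at least $D^D$ satisfy $\hh(P)\leq c\,D^{-1/g}(\log D)^{1/g}$.
\end{enumerate}
\end{coro}

\noindent By (3) and (4), the number of points passes from subexponential to superexponential at the height $D^{-1/g}$, up to logarithms. We also show that the exceptional points can only generate fields of small discriminant.

\begin{theo}\label{theo2} If $A$ is geometrically simple, every point $P$ of degree $D$ satisfies
\[\log\rd k(P)\leq c\log 3D+c\left(D^{\frac1g}\,\hh(P)+D\,\hh(P)^g\right)(\log 3D)^\kappa.\]
In particular, $\hh(P)\gg D^{-1/g}(\log 3D)^{-\kappa}$ as soon as $\rd k(P)\geq(3D)^{c+1}$.
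\end{theo}

\noindent For comparison, Silverman's inequality \cite{silverman} gives $\log\rd k(P)\leq cD(1+\hh(P))$.

We do not prove Conjecture \ref{conj1}. It predicts that the exceptions in (1), (2) and (3) are essentially the torsion points, whereas we only bound their number and their discriminants. The exponent $\kappa$ is large: our proof gives $\kappa=g^2(2g^2+6g+5)+7$.

\medskip

\noindent The proof rests on two transcendence constructions. The first bounds the number of small points on a hypersurface. It follows the scheme used for tori by Amoroso and David \cite{amodavid} and by Amoroso and Viada \cite{av1}, \cite{av2}, and the descent is that of the last two authors. In \cite{ratazzi2} the gain at a prime $p$ comes from a lift of Frobenius. Here we only use that $[p]$ factors through Frobenius modulo $p$, which holds at every place of good reduction. The second construction is archimedean, and is related to Masser's. We sort the points of degree $D$ according to the approximate position of only $R$ of their conjugates, with $R$ about $D^{1+1/g}t$, and we show that each class lies on one hypersurface of controlled degree. This settles the heights below the threshold. Above it, the result on hypersurfaces and a linear form of Kneser's addition theorem show that a Galois orbit imposes independent conditions in degree about $Dt^{g-1}$, instead of $D$. A determinant then separates the orbits and bounds the discriminants. Finally, the lower bound comes from an Eisenstein construction on the preimage of a fixed curve under a multiplication.

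\section{Small sections, multiplications and Frobenius}

Replacing $\LL$ by $\LL^4$, we may assume that $\LL$ gives a projectively normal embedding $A\subset\PP^r$. By Bertini's theorem we can choose the coordinates so that $X_0,\ldots,X_g$ have no common zero on $A$, and so that
\[\Gamma=A\cap\{X_2=\cdots=X_g=0\}\]
is a smooth curve through the origin ($\Gamma=A$ if $g=1$). We put $E_n=H^0(A,\LL^n)$ and call its elements \textit{sections of degree $n$}. They are defined over $k$, and $\dim E_n=(r+1)n^g$ for $n\geq1$.

\subsection{Small sections}

The next lemma is a variant of the classical stretched embeddings (see \cite{davidhindry}). Bases of this kind are also used by Looper \cite{looper}.

\begin{lemme}\label{base} There are numbers $b_v\geq0$, almost all zero, and for each $n\geq1$ a basis $\mathcal{B}_n$ of $E_n$, such that every combination $s$ of elements of $\mathcal{B}_n$ with coefficients in $\{-1,0,1\}$ satisfies $\|s\|_v\leq(2n)^{b_v}$ for all $v$.
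\end{lemme}
\dem Let $a>4g$ and $\mathcal{F}=[2]_*\LL^a$. For $i\geq1$ we have $H^i(\mathcal{F}\otimes\LL^{-i})=H^i(\LL^{a-4i})=0$, so $\mathcal{F}$ is $0$-regular. By \cite[Lecture 14]{mumford}, the map $H^0(\mathcal{F})\otimes E_m\to H^0(\mathcal{F}\otimes\LL^m)$ is onto for all $m\geq0$. In other words, $E_{a+4m}=E_a\cdot[2]^*E_m$. Every $n>4g+4$ can be written as $a+4m$ with $4g<a\leq4g+4$ and $m\geq1$. By induction, $E_n$ is spanned by products of at most $1+\log_4n$ sections $[2^j]^*s$, where $s$ belongs to fixed bases of $E_1,\ldots,E_{4g+4}$. We extract $\mathcal{B}_n$ from these products. Since $\|[2^j]^*s\|_v=\|s\|_v$, the bound holds for the elements of $\mathcal{B}_n$. It holds for their combinations after enlarging $b_v$ at the archimedean places.\fin

\defi A \textit{small section} of degree $n$ is a non-zero combination as in Lemma \ref{base}. We put $c_1=\sum_vn_vb_v$.

\begin{lemme}\label{liouville} Let $F$ be a small section of degree $n$, let $P$ be a point of degree $D$ with $F(P)\neq0$, and let $v$ be a place. If $\|F(\sigma P)\|_v\leq e^{-\rho}(2n)^{b_v}$ for $R$ of the embeddings $\sigma$ of $k(P)$ in $\CC_v$, then
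\[n_v\frac{R}{D}\,\rho\leq n\,\hh(P)+c_1\log 2n.\]
\end{lemme}
\dem In (\ref{hauteur}), use the hypothesis for these $R$ terms and Lemma \ref{base} for the others.\fin

We shall also need Taylor expansions at $v_0$. Write $A(\CC)=\CC^g/\Omega$, with coordinates orthonormal for the Riemann form of $\LL$, and put $|z|=\max|z_i|$. For $x\in A(\CC)$, the pull-back of $\LL$ by $z\mapsto x+z$ has a holomorphic frame of norm $\exp(-\frac{\pi}{2}\sum|z_i|^2)$. In this frame, a section $s$ of degree $n$ becomes an entire function
\[f_{s,x}(z)=\sum_{\mu\in\mathbb{N}^g}a_\mu(s,x)\left(\sqrt n\,z\right)^\mu,\]
whose coefficients are linear in $s$. The frame has norm at most $1$, and we may apply Cauchy's inequalities on the polydisc $|z|\leq n^{-1/2}$. This gives
\begin{equation}\label{cauchy}
\|s(x+z)\|_{v_0}\leq|f_{s,x}(z)|,\qquad|a_\mu(s,x)|\leq e^{\pi g/2}\|s\|_{v_0}.
\end{equation}

\subsection{Multiplication by a prime}

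For a subvariety $W$ of $A$ over $k$, let $H(W,n)$ be the codimension in $E_n$ of the space of sections vanishing on $W$. We use freely that a projective variety of pure dimension and degree $\delta$ is the zero set of forms of degree at most $\delta$.

\begin{prop}\label{hilbert}\textnormal{(Chardin, Chardin--Philippon)} Let $W$ have pure dimension $d$. Then $H(W,n)\leq\binom{n+d}{d}\deg W$. Suppose in addition that the geometric components of $W$ are components of the zero set in $\PP^r$ of a family of forms of degree at most $\delta$, and put $m=(r-d)(\delta-1)$. Then $H(W,n)\geq\binom{n-m+d}{d}\deg W$ for $n>m$.
\end{prop}
\dem See \cite{chardin} and \cite[Corollaire 3]{chphi}.\fin

\defi A $k$-irreducible subvariety $W$ of $A$ is \textit{incompletely defined in degree $N$} if its geometric components are components of the zero set of a subspace of $E_N\otimes\kb$.

\medskip

\noindent For such a $W$, of dimension $d$, B\'ezout's theorem gives $\deg W\leq N^{g}\deg A$. Proposition \ref{hilbert}, with $\delta=N\deg A$, gives
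\begin{equation}\label{minhilbert}
H(W,n)\geq\frac{(n/2)^d}{d!}\deg W\qquad\text{for }n\geq c_2N,\quad\text{where }c_2=2r\deg A.
\end{equation}

\noindent The second part of the following lemma goes back to Dobrowolski \cite{dob}; compare \cite{davidhindry}.

\begin{lemme}\label{multiplication} Suppose that $A$ is geometrically simple. Let $W\neq A$ be $k$-irreducible, of dimension $d$, and incompletely defined in degree $N$.
\begin{enumerate}
\item For every prime $p$, the variety $[p]W$ is incompletely defined in degree $p^{2g}N$.
\item We have $\deg[p]W=p^{2d}\deg W$ for all primes $p$, with at most $c\log 2N$ exceptions.
\end{enumerate}
\end{lemme}
\dem Let $W_1$ be a geometric component of $W$.

(1) Let $I\subset E_N\otimes\kb$ be the space of all sections vanishing on $W$, and let $X$ be its zero set. Then $X$ is defined over $k$, and $W_1$ is a component of $X$. The set $S_1=\{\tau\in A[p]:W_1+\tau\subset X\}$ contains $0$, and by Galois conjugation its cardinality $m$ does not depend on $W_1$. Let $Y$ be the set of $y\in A$ that have at least $m$ preimages under $[p]$ in $X$. It contains $[p]W$.

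For $G\in I$, the power $G^{p^2}$ is a section of $[p]^*\LL^N$. The $j$-th elementary symmetric function of its values along the fibres of $[p]$ is a section $e_j(G)\in E_{jN}\otimes\kb$. The $e_j(G)$ with $p^{2g}-m<j\leq p^{2g}$ all vanish at $y$ exactly when $G$ has at least $m$ zeros above $y$. For a given $y$, a general $G\in I$ vanishes above $y$ only at points of $X$. Hence $Y$ is the zero set of these sections $e_j(G)$. After multiplication by monomials, it is the zero set of sections of degree $p^{2g}N$.

Let $Y_1$ be a component of $Y$ containing $[p]W_1$, and let $W_2$ be a component of $[p]^{-1}Y_1$ containing $W_1$. Since $[p]$ is \'etale, $\dim W_2=\dim Y_1$. The closed sets $\bigcap_{\tau\in S}(X-\tau)$, with $S\subset A[p]$ of cardinality $m$, cover $W_2$, so one of them contains it. For that set $S\subset S_1$, hence $S=S_1$ and $0\in S$. Therefore $W_2\subset X$, which forces $W_2=W_1$ and $Y_1=[p]W_1$.

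(2) For $a\geq1$, let $K_a\subset K_1$ be the function field of $[a]W$, and put $\delta(a)=[K_1:K_a]$. The projection formula gives $\delta(a)\deg[a]W=a^{2d}\deg W$. The integer $\delta(a)$ is the number of $\tau\in A[a]$ such that $W_1+\tau$ is a geometric component of $W$. The stabilizer $\bigcap_{w\in W_1}(W_1-w)$ of $W_1$ is finite, because $A$ is geometrically simple. By B\'ezout's theorem its order is at most $(\deg W)^g\deg A$. Thus $\delta(a)\leq(\deg W)^{g+1}\deg A\leq(2N)^c$ for all $a$.

If $a$ and $b$ are coprime, then $K_1=K_aK_b$, so that $\delta(b)\leq[K_a:K_{ab}]$. This means $\delta(a)\delta(b)\leq\delta(ab)$. Hence there are at most $c\log 2N$ primes with $\delta(p)\geq2$.\fin

\subsection{Frobenius morphisms}

For each prime $p$ that splits completely in $k$, fix a place $v$ above $p$, so that $k_v=\QQ_p$. Let $\mathcal{A}$ be the closure of $A$ in $\PP^r_{\ZZ_p}$, and put $\mathcal{E}_n=H^0(\mathcal{A},\mathcal{O}(n))$. By spreading out, the following properties hold for all but finitely many of these primes:
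\begin{itemize}
\item $p$ is odd, $b_v=0$, the scheme $\mathcal{A}$ is abelian, and $\mathcal{O}(1)$ induces the canonical metric;
\item $\mathcal{E}=\bigoplus_{n\geq0}\mathcal{E}_n$ is generated over $\mathcal{S}=\ZZ_p[X_0,\ldots,X_g]$ by at most $c$ homogeneous elements, with $c$ independent of $p$.
\end{itemize}
Let $\mathcal{P}$ be the set of primes with these properties. It has positive density. For $p\in\mathcal{P}$, the lattice $\mathcal{E}_n$ is the unit ball of $E_n\otimes k_v$, so it contains $\mathcal{B}_n$. Moreover $\mathcal{E}_n/p\mathcal{E}_n=H^0(A_v,\LL^n)$, where $A_v$ is the special fibre.

The variety $[p]W$ usually has degree $p^{2d}\deg W$. The next proposition says that, $p$-adically, it behaves like a variety of degree only $p^d\deg W$.

\begin{prop}\label{frobenius} Let $p\in\mathcal{P}$, let $W\subset A$ be $k$-irreducible of dimension $d$, and let $n\geq T\geq1$ be integers. The sections $s\in\mathcal{E}_n$ such that
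\[\|s([p]x)\|_v\leq p^{-T}\qquad\text{for all }x\in W(\CC_v)\]
form a subgroup of index $p^\lambda$, with $\lambda\leq c\,T^{g+2-d}(np)^d\deg W$.
\end{prop}
\dem On $A_v$ we have $[p]=\mathrm{Ver}\circ\mathrm{Frob}$, where $\mathrm{Frob}$ is the absolute Frobenius, since the residue field is $\FF_p$. So $(\mathrm{Ver}^*\LL)^p\simeq\LL^{p^2}$, and the class of $\mathrm{Ver}^*\LL\otimes\LL^{-p}$ is killed by $p$. It therefore lies in $\mathrm{Pic}^0$. Being symmetric, it is also killed by $2$, and so it is trivial.

Consequently $\mathrm{Ver}^*$ induces a linear map $\mathcal{E}_m/p\to\mathcal{E}_{mp}/p$. If $s'\in\mathcal{E}_{mp}$ lifts the image of $s\in\mathcal{E}_m$, then $[p]^*s$ is congruent modulo $p$ to a unit times $(s')^p$. When $s'$ can be chosen to vanish on $W$, we get $\|s([p]x)\|_v\leq p^{-1}$ on $W(\CC_v)$. The sections vanishing on $W$ form a saturated sublattice of $\mathcal{E}_{mp}$ of corank $H(W,mp)$. So this costs at most $H(W,mp)$ linear conditions over $\FF_p$.

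Let $\mathfrak{a}\subset\mathcal{S}$ be the homogeneous ideal whose forms are those satisfying $\|s([p]x)\|_v\leq p^{-1}$ on $W(\CC_v)$. It contains $p$. By the above, its image $\overline{\mathfrak{a}}$ in $\overline{\mathcal{S}}=\FF_p[X_0,\ldots,X_g]$ has codimension at most $H(W,mp)\leq(mp+1)^d\deg W$ in degree $m$.

Choose a monomial order, and write each monomial as $X^{T\alpha+\beta}$ with $0\leq\beta_i<T$. If this monomial is not in the initial ideal of $\overline{\mathfrak{a}}^{\,T}$, then $X^\alpha$ is not in the initial ideal of $\overline{\mathfrak{a}}$. There are $T^{g+1}$ choices for $\beta$. So in any degree $m\leq n$, the quotient $\overline{\mathcal{S}}/\overline{\mathfrak{a}}^{\,T}$ has dimension at most
\[T^{g+1}(np/T+1)^d\deg W\leq2^d\,T^{g+1-d}(np)^d\deg W.\]
The powers of $p$ filter $\mathcal{S}/\mathfrak{a}^T$ in $T$ steps, and each graded piece is a quotient of $\overline{\mathcal{S}}/\overline{\mathfrak{a}}^{\,T}$. Since $\mathcal{E}$ has at most $c$ generators, $\mathcal{E}/\mathfrak{a}^T\mathcal{E}$ has length at most $c\,T^{g+2-d}(np)^d\deg W$ in degree $n$. Finally, every element of degree $n$ of $\mathfrak{a}^T\mathcal{E}$ satisfies the required inequality.\fin

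\section{Data}

\subsection{Situation}

From here until the end of \S\ref{orbites}, the variety $A$ is geometrically simple. We carry out two constructions in parallel. Both depend on a real number $\ell$, which we suppose larger than a constant depending only on $(A,\LL,k)$. Put
\[a=2g^2+6g+5,\qquad\kappa_0=ga.\]

\noindent\textbf{Situation I.} We are given a $k$-irreducible subvariety $W$ of dimension $d$, with $1\leq d<g$. It is incompletely defined in degree $N$, and $\log N\leq\ell$.

\medskip

\noindent\textbf{Situation II.} We are given $D$ and $t>0$, and $\ell=\log D$. We suppose that the integer
\begin{equation}\label{defR}
R=\left\lceil D^{1+\frac1g}\,t\,\ell^{\kappa_0+6}\right\rceil
\end{equation}
is at most $D$. We are also given points $x_1,\ldots,x_R$ of $A(\CC)$, not necessarily distinct.

\subsection{Choice of parameters}

In Situation I, we choose $p\in\mathcal{P}$ such that
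\[\ell^{g+2}\leq p\leq2\ell^{g+2}\qquad\text{and}\qquad\deg[p]W=p^{2d}\deg W.\]
This is possible: by Chebotarev's theorem the interval contains more than $\ell^2$ primes of $\mathcal{P}$, and Lemma \ref{multiplication} excludes at most $c\ell$ of them. We put
\[T=\lceil\ell\rceil,\qquad n=c_2p^{2g}N.\]
Since $a=(2g+2)(g+2)+1$, we have
\begin{equation}\label{param1}
np^2\leq\lfloor\ell^a\rfloor N,\qquad\log 2n\leq2\ell.
\end{equation}

In Situation II, we put
\[U=\left\lceil D\ell^2/R\right\rceil,\qquad L=\left\lceil\left(\ell RU^{g+1}\right)^{1/g}\right\rceil.\]
As $R\leq D$, we have $\ell^2\leq U\leq2D\ell^2/R$, and so $L\leq8\ell^5D^{1+1/g}/R$. It follows that
\begin{equation}\label{param2}
L\leq D^3,\qquad Lt\leq8\,\ell^{-\kappa_0-1}.
\end{equation}
We write $\mathbb{D}(x)$ for the set of points $x+z$ of $A(\CC)$ with $|z|\leq1/(3\sqrt L)$.

\section{Siegel's lemma}

\textbf{Goal:} to find small sections that take very small values at one place, along $[p]W$ in Situation I and near the $x_i$ in Situation II. We impose no exact vanishing, and the box principle is enough.

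\begin{prop}\label{siegel1} In Situation I, there is a small section $F$ of degree $n$, not identically zero on $[p]W$, such that $\|F([p]x)\|_v\leq p^{-T}$ for all $x\in W(\CC_v)$.
\end{prop}
\dem Put $H=H([p]W,n)$. Lemma \ref{multiplication} and (\ref{minhilbert}) give $H\geq c^{-1}n^dp^{2d}\deg W$. With $\lambda$ as in Proposition \ref{frobenius}, and using $d\geq1$, we get
\[\frac{\lambda\log p}{H}\leq c\,\frac{T^{g+1}\log p}{p}\leq c\,\frac{\log\ell}{\ell}.\]
Thus $p^\lambda<2^H$. Choose $H$ elements of $\mathcal{B}_n$ that are linearly independent on $[p]W$. Two of their $2^H$ subset sums are congruent modulo the subgroup of Proposition \ref{frobenius}. We take for $F$ their difference.\fin

\begin{prop}\label{siegel2} In Situation II, there is a small section $F$ of degree $L$ such that $\|F(x)\|_{v_0}\leq e^{-U/2}(2L)^{b_{v_0}}$ for all $x\in\mathbb{D}(x_1)\cup\cdots\cup\mathbb{D}(x_R)$.
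\end{prop}
\dem Put $M=(2L)^{b_{v_0}}$ and $|\mu|=\sum\mu_i$. To each subset sum $s$ of $\mathcal{B}_L$, attach the numbers $a_\mu(s,x_i)/M$ with $i\leq R$ and $|\mu|<U$. There are at most $RU^g$ of them. By (\ref{cauchy}) they lie in the disc of radius $e^{\pi g/2}$, which can be covered by $e^{3U}$ sets of diameter at most $e^{-U}$. The number of subset sums is at least $2^{L^g}>\exp(3RU^{g+1})$. So the difference $F$ of two of them satisfies $|a_\mu(F,x_i)|\leq e^{-U}M$ for all $i$ and all $|\mu|<U$. For $|z|\leq1/(3\sqrt L)$, the inequalities (\ref{cauchy}) then give
\[\|F(x_i+z)\|_{v_0}\leq Me^{-U}\sum_{|\mu|<U}3^{-|\mu|}+Me^{\pi g/2}\sum_{|\mu|\geq U}3^{-|\mu|}\leq cMe^{-U}.\]
This is at most $Me^{-U/2}$, because $U\geq\ell^2$.\fin

\section{Extrapolation}

The product formula now turns small values into zeros.

\begin{prop}\label{extra1} In Situation I, there is a section of degree at most $\lfloor\ell^a\rfloor N$ that is not identically zero on $W$ and vanishes at every $x\in W(\kb)$ with $\hh(x)\leq(\lfloor\ell^a\rfloor N)^{-1}$.
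\end{prop}
\dem Take $[p]^*F$, with $F$ as in Proposition \ref{siegel1}. It has degree $np^2$ and is not identically zero on $W$. Let $x$ be as in the statement, and suppose that $F([p]x)\neq0$. Since $W$ is defined over $k$, Lemma \ref{liouville} applies to all the conjugates of $[p]x$, with $\rho=T\log p$. By (\ref{param1}) it gives
\[\frac{\ell\log p}{[k:\QQ]}\leq np^2\,\hh(x)+c_1\log 2n\leq1+2c_1\ell.\]
This is false for large $\ell$, because $p\geq\ell$.\fin

\begin{prop}\label{extra2} In Situation II, the section $F$ of Proposition \ref{siegel2} vanishes at every point $P$ of degree $D$ and height at most $t$ that has at least $R$ conjugates in $\mathbb{D}(x_1)\cup\cdots\cup\mathbb{D}(x_R)$.
\end{prop}
\dem Otherwise Lemma \ref{liouville} and (\ref{param2}) give
\[n_{v_0}\frac{\ell^2}{2}\leq n_{v_0}\frac{RU}{2D}\leq Lt+c_1\log 2L\leq1+4c_1\ell,\]
which is false for large $\ell$.\fin

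\section{Conclusion}

\subsection{Small points on a hypersurface}

\begin{prop}\label{hypersurface} There is $c_3\geq1$ with the following property. Put $\Theta(N)=c_3N(\log 3N)^{\kappa_0}$. A non-zero section of degree $N\geq1$ has at most $\Theta(N)^g$ zeros in $A(\kb)$ of height at most $1/\Theta(N)$.
\end{prop}
\dem This is clear for $g=1$, so let $g\geq2$. After multiplying the section by a power of $X_0$ and enlarging $c_3$, we may assume that $N$ is large. Let $V$ be the zero set of the section. Put $\ell=2\log N$ and $N_j=\lfloor\ell^a\rfloor^{j-1}N$ for $1\leq j\leq g$, so that $\log N_j\leq\ell$. Let $\Sigma$ be the set of points of $V(\kb)$ of height at most $1/N_g$.

We claim that for every $k$-irreducible $Y\subset V$ of positive dimension, some section of degree at most $N_g$ vanishes on $\Sigma\cap Y$ but not on $Y$. Suppose that this fails for some $Y$. Let $Z_j$ be the zero set of all the sections of degree at most $N_j$ that vanish on $Y$. Let $d_j$ be the largest dimension of a $k$-irreducible component of $Z_j$ containing $Y$. Then
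\[g-1\geq d_1\geq\cdots\geq d_g\geq1,\]
so $d_j=d_{j+1}$ for some $j<g$. A component $W\supset Y$ of $Z_{j+1}$ of this dimension is also a component of $Z_j$, and so it is incompletely defined in degree $N_j$. Proposition \ref{extra1} gives a section of degree at most $N_{j+1}$ that vanishes on $\Sigma\cap W$ but not on $W$. By our assumption it vanishes on $Y$, hence on $Z_{j+1}$, hence on $W$. This contradiction proves the claim.

Now start from the $k$-irreducible components of $V$, whose total degree is at most $N\deg A$. Replace each of them by the components of its intersection with a section given by the claim, and repeat. At each step the union still contains $\Sigma$, the dimension drops by one, and the total degree is multiplied by at most $N_g$. After $g-1$ steps we find $\operatorname{card}\Sigma\leq N_g^g\deg A$. Since $N_g\deg A\leq\Theta(N)$ for large $N$, the proposition follows.\fin

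\rem By Proposition \ref{hilbert}, a $k$-irreducible $V\neq A$ lies in the zero set of a non-zero section of degree $N\leq c(\deg V)^{1/(g-\dim V)}$. If $\dim V\geq1$, its points of height at most $1/\Theta(N)$ are therefore not Zariski dense, and Zhang's inequality \cite{zhang} gives $\hh(V)/\deg V\gg1/\Theta(N)$. This is a bound of the type proved in \cite{ratazzi1} and \cite{galateau}. So, up to logarithms, the points counted in Corollary \ref{coro1}(3) account for all possible exceptions to Conjecture \ref{conj1}.

\subsection{Separation of orbits and discriminants}\label{orbites}

We write $\overline{\{P\}}$ for the set of conjugates of $P$ over $k$. For $D\geq1$ and $t>0$, put
\[\nu=\min\left(D,\ \left\lceil c_4\left(D^{\frac1g}+Dt^{g-1}\right)(\log 3D)^{g\kappa_0}\right\rceil\right),\]
where $c_4$ is a sufficiently large constant.

\begin{prop}\label{interpolation} If $P$ has degree $D$ and height at most $t$, then $H(\overline{\{P\}},n)=D$ for all $n\geq\nu$.
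\end{prop}
\dem The function $H(\overline{\{P\}},n)$ is non-decreasing in $n$, and it equals $D$ for $n\geq D$. Put
\[y=\min\left(\frac1t,\frac{D^{1/g}}{2}\right),\qquad N=\left\lfloor\frac{y}{c_3(\log 3D)^{\kappa_0}}\right\rfloor,\]
and note that $Dy^{1-g}\leq2^g(D^{1/g}+Dt^{g-1})$. If $N=0$, this shows that $\nu=D$, and we are done.

Suppose that $N\geq1$. Then $\Theta(N)\leq y$, so $t\leq1/\Theta(N)$ and $\Theta(N)^g<D$. By Proposition \ref{hypersurface}, no non-zero section of degree $N$ vanishes at $P$, since it would vanish at all $D$ conjugates. Choose a coordinate $X_i$ that is non-zero at $P$. The $k$-vector space
\[B=\left\{(s/X_i^N)(P)\ :\ s\in E_N\right\}\subset k(P)\]
has dimension at least $N^g$, contains $1$, and generates the field $k(P)$.

We use the linear Kneser theorem of Hou, Leung and Xiang \cite{hlx}. It states that if $B_1,B_2$ are non-zero subspaces of a finite separable extension of $k$, and $K$ is the subfield stabilizing the span $B_1B_2$ of their products, then
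\[\dim B_1B_2\geq\dim B_1+\dim B_2-\dim K.\]
Put $j=\lceil2D/N^g\rceil$, and let $K$ be the stabilizer of $B^j$. For $1\leq m\leq j$, the stabilizer of $(KB)^m$ contains $K$ and stabilizes $(KB)^j=B^j$, so it equals $K$. By induction,
\[\dim B^j\geq j\,(\dim KB-\dim K).\]
If $KB=K$, then $K\supset B$, so $K=k(P)=B^j$. Otherwise $\dim KB\geq2\dim K$, and $\dim B^j\geq jN^g/2\geq D$. In both cases $H(\overline{\{P\}},jN)=D$. Finally,
\[jN\leq3DN^{1-g}\leq c\,Dy^{1-g}(\log 3D)^{g\kappa_0},\]
which gives the result when $c_4$ is large enough.\fin

We now form an interpolation determinant. Let $Z\subset A(\kb)$ be a Galois-stable set of $M$ points with $H(Z,n)=M$. Choose $s_1,\ldots,s_M\in\mathcal{B}_n$ that are independent on $Z$, and a Galois-equivariant family of non-zero vectors $e_z\in\LL^n_z$. The determinant $\delta=\det(s_i(z)/e_z)$ satisfies $\delta^2\in k^\times$. For each place $v$, embed $\kb$ in $\CC_v$ over $k$ and put $\Delta_v=|\delta|_v\prod_z\|e_z\|_v$. This is the norm of $\det(s_i(z))$ in $\bigotimes_z\LL^n_z$, so it can be computed in any frames. The product formula and (\ref{hauteur}) give
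\begin{equation}\label{produit}
\sum_vn_v\log\Delta_v=-n\sum_{z\in Z}\hh(z).
\end{equation}
Lemma \ref{base} and Hadamard's inequality give
\begin{equation}\label{hadamard}
\Delta_v\leq(2n)^{Mb_v}\quad(v\text{ finite}),\qquad\Delta_v\leq M^{M/2}(2n)^{Mb_v}\quad(v\text{ infinite}).
\end{equation}

\medskip

\noindent\textbf{Proof of Theorem \ref{theo2} } Take $t>\hh(P)$, $Z=\overline{\{P\}}$ and $n=\nu$. Let $\mathfrak{d}$ be the discriminant of $k(P)/k$, and let $v$ be finite. The numbers $s_i(P)/e_P$ lie in the fractional ideal of $k(P)\otimes k_v$ defined by
\[|\sigma\alpha|_v\,\|e_{\sigma P}\|_v\leq(2n)^{b_v}\qquad\text{for all }\sigma.\]
If $\beta$ generates this ideal, then $\delta^2$ is divisible at $v$ by $\mathrm{N}_{k(P)/k}(\beta)^2\,\mathfrak{d}$. Hence $\Delta_v\leq|\mathfrak{d}|_v^{1/2}(2n)^{Db_v}$. We insert this and the archimedean part of (\ref{hadamard}) in (\ref{produit}). As $\nu\leq D$, we obtain
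\[\log\rd k(P)-\log\rd k=\frac{\log\mathrm{N}_{k/\QQ}\,\mathfrak{d}}{D[k:\QQ]}\leq2\nu t+c\log 3D.\]
It remains to use the definition of $\nu$ and to let $t$ tend to $\hh(P)$.\fin

\begin{prop}\label{separation} There is $c_5$ with the following property. Let $P$ and $Q$ have degree $D$ and height at most $t$. Suppose that their conjugates can be numbered so that $Q_i=P_i+z_i$ in $A(\CC)$, with
\[|z_i|\leq\varepsilon:=\exp\left(-c_5(\nu t+\log 3D)\right)\qquad(1\leq i\leq D).\]
Then $P$ and $Q$ are conjugate.
\end{prop}
\dem Suppose that they are not. By Proposition \ref{interpolation}, the space $E_\nu\otimes\kb$ is spanned by sections that vanish at all the $P_i$ but at most one. One of these sections is non-zero at $Q$. Multiplying it by a suitable linear form gives a section $G$ of degree $\nu+1$ that vanishes on $\overline{\{P\}}$ and not at $Q$. The space of sections vanishing on $\overline{\{P\}}$ is defined over $k$, so we may take $G\in E_{\nu+1}$. Then $G\cdot E_\nu$ vanishes on $\overline{\{P\}}$ and has rank $D$ on $\overline{\{Q\}}$. Hence $Z=\overline{\{P\}}\cup\overline{\{Q\}}$ satisfies $H(Z,n)=2D$ for $n=2\nu+1\leq3D$.

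We compute $\Delta_{v_0}$ using, at both $P_i$ and $Q_i$, the frame centred at $P_i$. We subtract the column of $P_i$ from that of $Q_i$. For large $c_5$ we have $\sqrt n\,\varepsilon\leq1/2$, and (\ref{cauchy}) gives
\[|f_{s,P_i}(z_i)-f_{s,P_i}(0)|\leq c\sqrt n\,\varepsilon\,\|s\|_{v_0}.\]
So the bound (\ref{hadamard}) for $\Delta_{v_0}$ improves by the factor $(c\sqrt n\,\varepsilon)^D$. Now (\ref{produit}) yields
\[n_{v_0}\log(1/\varepsilon)\leq6\nu t+c\log 3D,\]
with $c$ independent of $c_5$. This is false when $c_5$ is large.\fin

\subsection{The upper bound}

\noindent\textbf{Proof of (\ref{majoration}) } Put $\kappa=g\kappa_0+7$. Suppose first that $A$ is geometrically simple, and allow any $t>0$. Let $\NN'(D,t)$ be the number of points of degree exactly $D$ and height at most $t$. We show that
\begin{equation}\label{exact}
\log\NN'(D,t)\leq c\log 3D+c\left(D^{1+\frac1g}t+D^2t^g\right)(\log 3D)^\kappa.
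\end{equation}

Cover $A(\CC)$ by at most $c\varepsilon^{-2g}$ polydiscs of radius $\varepsilon/2$. By Proposition \ref{separation}, an orbit is determined by a list of $D$ polydiscs containing its respective points. So $\NN'(D,t)\leq D(c\varepsilon^{-2g})^D$, that is,
\begin{equation}\label{grossier}
\log\NN'(D,t)\leq cD\log 3D+c\left(D^{1+\frac1g}t+D^2t^g\right)(\log 3D)^{g\kappa_0}.
\end{equation}
This proves (\ref{exact}) for bounded $D$. Let $D$ be large, put $\ell=\log D$, and define $R$ by (\ref{defR}). If $R>D$, then $D\ell\leq D^{1+1/g}\,t\,\ell^{\kappa_0+7}$, and (\ref{exact}) again follows from (\ref{grossier}).

If $R\leq D$, we are in Situation II. Cover $A(\CC)$ by at most $cL^g$ sets $\mathbb{D}(x)$. Each point to be counted has at least $R$ conjugates in the union of some list of $R$ of these sets. By Proposition \ref{extra2}, the points attached to a given list are zeros of a single non-zero section of degree $L$. By (\ref{param2}) we have $\Theta(L)\,t\leq c/\ell\leq1$, so Proposition \ref{hypersurface} bounds their number by $\Theta(L)^g$. Therefore
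\[\NN'(D,t)\leq(cL^g)^R\,\Theta(L)^g\leq\exp(cR\ell).\]
Since $R\ell\leq\ell+D^{1+1/g}\,t\,\ell^{\kappa_0+7}$, this proves (\ref{exact}). Summing over the degrees gives the same bound for $\NN(D,t)$.

For a general $A$, choose a finite extension $k'/k$ and an isogeny $\varphi:A\to\prod A_i$ over $k'$, where the $A_i$ are geometrically simple of dimensions $g_i\geq\gamma$. Fix an ample symmetric line bundle on each $A_i$. If $P$ is counted by $\NN(D,t)$, each coordinate of $\varphi(P)$ has degree at most $D$ over $k'$ and height at most $ct$. We multiply the bounds for the $A_i$ and the order of $\ker\varphi$. Since $D^{1/g_i}\leq D^{1/\gamma}$ and $t^{g_i}\leq t^\gamma$ for $t\leq1$, we obtain (\ref{majoration}).\fin

\noindent When $Dt^\gamma\geq\log 3D$, both $\log 3D$ and $D^{1+1/\gamma}t$ are at most $D^2t^\gamma$. This gives the right-hand inequality of (\ref{encadrement}).

\subsection{The lower bound}

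To finish the proof of Theorem \ref{theo1}, it is enough to apply the next proposition to an abelian subvariety of dimension $\gamma$, over a finite extension $k'$ where it is defined, with $\lfloor D/[k':k]\rfloor$ in place of $D$.

\begin{prop}\label{minoration} If $0<t\leq1$ and $Dt^g\geq c\log 3D$, then $\log\NN(D,t)\geq c^{-1}D^2t^g$.
\end{prop}
\dem Fix once and for all a prime $p\in\mathcal{P}$ such that the closure of $\Gamma$ in $\mathcal{A}$ is smooth over $\ZZ_p$. For $m$ prime to $p$, put $\Gamma_m=[m]^{-1}\Gamma$. This curve is \'etale over $\Gamma$, and it is a complete intersection of ample divisors, so it is smooth and geometrically connected. Its closure $\mathcal{C}$ in $\mathcal{A}$ is smooth over $\ZZ_p$, and therefore has an integral special fibre. It contains the zero section $O$. The map
\[u=(X_0:X_1)\circ[m]:\Gamma_m\to\PP^1\]
has degree $\delta=m^{2g}\deg A$, and $u^*\mathcal{O}(1)\simeq\LL^{m^2}$.

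Let $q$ be an integer and $n=qm^2$, and suppose that $q\geq\max(c_2,\log 2n)$. A section of degree $n$ that is non-zero on $\Gamma_m$ has $q\delta$ zeros on it, counted with multiplicity. The curve $\Gamma_m$ is defined by sections of degree $m^2$, so (\ref{minhilbert}) gives $H:=H(\Gamma_m,n)\geq q\delta/2$. Choose $s_1,\ldots,s_H\in\mathcal{B}_n$ that are independent on $\Gamma_m$. Let $\Lambda$ be the lattice of their $\QQ_p$-linear combinations that extend to sections on $\mathcal{C}$. It contains the $s_i$, and $\Lambda/p\Lambda$ embeds in the space of sections on the special fibre.

\smallskip

\textit{A family of Eisenstein sections.} Let $e$ be the largest order of vanishing at $O$ of a non-zero element of $\Lambda/p\Lambda$. Then $e\geq H-1\geq q\delta/4$, and the elements of order at least $e$ form a line. Lift a generator of this line to $G_0=\sum\alpha_is_i\in\Lambda$. Adding $pX_j^n$ if necessary, where $X_j$ is a coordinate that is a unit at $O$, we may assume that $G_0(O)$ has valuation exactly $1$.

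By strong approximation, there are $\beta_i\in k$, integral at all finite places other than $v$, with $\beta_i-\alpha_i\in p^2\ZZ_p$. After translation by $p^2\mathcal{O}_k$, their archimedean absolute values are at most $c$. Consider the $2^{qH}$ sections
\[G=\sum_{i=1}^H(\beta_i+p^2y_i)\,s_i,\qquad y_i\in\{1,\ldots,2^q\}.\]
They are all congruent to $G_0$ modulo $p^2\Lambda$. By the Weierstrass preparation theorem, the expansion of $G$ along $O$, which lies in $\ZZ_p[[z]]$, is a unit times an Eisenstein polynomial of degree $e$. A root of this polynomial gives a zero $P_G$ of $G$ on $\Gamma_m$, of degree $e$ over $\QQ_p$. It is algebraic over $k$, and
\[q\delta/4\leq[k(P_G):k]\leq q\delta.\]

The expansion of any element of $\Lambda$ vanishing at $P_G$ is divisible by the same Eisenstein polynomial, so its reduction has order at least $e$ at $O$. These elements form a saturated sublattice, which therefore has rank one. A line contains at most $2^q$ of our sections. Hence the $P_G$ lie in at least $2^{q(H-1)}\geq2^{q^2\delta/4}$ distinct Galois orbits.

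\smallskip

\textit{Their height.} For a place $w$ of $k$, let $M_w$ be the supremum of $\|G(x)\|_w$ on $\Gamma_m(\CC_w)$. We have $M_v\leq1$, and Lemma \ref{base} applies at the other places. As $q\geq\log 2n$, this gives $\sum_wn_w\log M_w\leq cq$.

The norm of $G$ under $u$ is a binary form $\Phi$ over $k$ of degree $q\delta$, with divisor $u_*(\operatorname{div}G)$. The canonical metric of $\LL^{m^2}$ and the pull-back by $u$ of the max metric of $\mathcal{O}(1)$ both come from $\Gamma$. So their ratio is bounded above and below independently of $m$, and equals $1$ at all places outside a fixed finite set. The sum of the Weil heights $h$ of the roots of $\Phi$ is the weighted sum of the logarithms of its local Mahler measures, and each of these measures is at most the corresponding supremum norm. Thus
\[[k(P_G):k]\;h(u(P_G))\leq\delta\Big(\sum_wn_w\log M_w+cq\Big)\leq c\,q\delta,\]
and $h(u(P_G))\leq c$. On $\Gamma$, the height $\hh$ differs from $h(X_0:X_1)$ by a bounded function. We conclude that $\hh(P_G)\leq c_6/m^2$, with $c_6\geq1$ independent of $m$ and $q$.

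\smallskip

Finally, let $m$ be the least integer prime to $p$ with $m^2\geq c_6/t$, and let $q=\lfloor D/\delta\rfloor$. Then $\delta\leq ct^{-g}$ and $n\leq q\delta\leq D$. So the condition $q\geq\max(c_2,\log 2n)$ follows from the hypothesis on $Dt^g$. The points $P_G$ have degree at most $D$ and height at most $t$. Therefore
\[\log\NN(D,t)\geq\frac{q^2\delta}{4}\log2\geq\frac{D^2}{16\,\delta}\log2\geq c^{-1}D^2t^g.\]
This proves the proposition, and with it Theorem \ref{theo1}.\fin

\end{document}
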